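\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{claim}[subsection]{Claim}
\newtheorem{problem}[subsection]{Problem}
\newtheorem{example}[subsection]{Example}

\def\fg{\mathfrak{g}}
\def\BC{\mathbb{C}} \def\BN{\mathbb{N}} \def\BQ{\mathbb{Q}}
\def\BR{\mathbb{R}} \def\BZ{\mathbb{Z}}
\def\CB{\mathcal{B}} \def\CJ{\mathcal{J}} \def\CK{\mathcal{K}}
\def\CN{\mathcal{N}} \def\CR{\mathcal{R}} \def\CS{\mathcal{S}}
\def\CW{\mathcal{W}}
\def\be{\boldsymbol{e}} \def\bh{\boldsymbol{h}} \def\bk{\boldsymbol{k}}
\def\bl{\boldsymbol{l}} \def\bm{\boldsymbol{m}} \def\bn{\boldsymbol{n}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lead}{lead}
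\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[Shuffle algebras and the qKZ equations]{Shuffle algebras and
hypergeometric solutions of the quantum Knizhnik--Zamolodchikov equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the qKZ equations at generic level by $q$-hypergeometric integrals,
for every untwisted quantum affine algebra and every tensor product of
finite-dimensional simple modules. The slope factorization of the shuffle
algebra shows that these integrals form a fundamental solution, and computes
its determinant as a product over positive roots.
\end{abstract}

\maketitle

\section{Introduction}

Let $\fg$ be a simple Lie algebra with simple roots $\{\alpha_i\}_{i\in I}$.
Fix $q\in\BC^*$ which is not a root of unity, and a step $0<|\kappa|<1$. Take
finite-dimensional simple modules $V_1,\dots,V_r$ over the quantum affine
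algebra of $\fg$, with highest weights $\lambda_1,\dots,\lambda_r$, and put:
$$
V=V_1(a_1)\otimes\dots\otimes V_r(a_r),\qquad \lambda=\lambda_1+\dots+\lambda_r
$$
The \textbf{qKZ equations} of \cite{FR}, for a function $\Psi(a_1,\dots,a_r)$
with values in a weight space $V[\nu]$, read as follows for $1\le s\le r$:
\begin{multline}\label{eqn:qkz}
\Psi(\dots,\kappa a_s,\dots)=
R_{s+1,s}\Big(\frac{a_{s+1}}{\kappa a_s}\Big)\cdots
R_{rs}\Big(\frac{a_r}{\kappa a_s}\Big)\\
\cdot P_s\,R_{1s}\Big(\frac{a_1}{a_s}\Big)\cdots
R_{s-1,s}\Big(\frac{a_{s-1}}{a_s}\Big)\Psi(\dots,a_s,\dots)
\end{multline}
Here $R_{st}$ are the normalized $R$-matrices, and $P_s$ acts on
$V_s[\lambda_s-\bk]$ by $p^{\bk}=\prod_i p_i^{k_i}$ for a twist
$p\in(\BC^*)^I$. We write $\nu=\lambda-\bn$ with $\bn\in\BN^I$, and call $p$
\textbf{non-resonant} if:
\begin{equation}\label{eqn:nonres}
\kappa^dp^\alpha\neq q^{\pm(\alpha,\nu+k\alpha)}
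\end{equation}
for all $d\in\BZ$, all positive roots $\alpha$ and all $k\geq1$ with
$k\alpha\leq\bn$.

The differential KZ equations are solved by hypergeometric integrals for any
$\fg$ (\cite{SV}). Our purpose is to solve \eqref{eqn:qkz} in this way for any
$\fg$ and any $V_1,\dots,V_r$. We work with a space $\CN_{\bn}$ of rational
functions in $|\bn|$ variables, a subspace $\CJ_{\bn}(p)$ of total differences,
and a weight function $\omega_V$ whose $V[\nu]$-component lies in
$\CN_{\bn}\otimes V[\nu]$. To any \textbf{cycle} $\gamma$ we attach an explicit
Jackson integral of iterated residues, see \eqref{eqn:integral}:
$$
I_\gamma:\CN_{\bn}\longrightarrow\BC[[p_i]]_{i\in I}
$$
Let $I^0_\gamma$ be its constant term, and
$(x;\kappa)_\infty=\prod_{j\geq0}(1-\kappa^jx)$. The following theorem
collects Propositions \ref{prop:converge}, \ref{prop:qkz}, \ref{prop:span},
\ref{prop:det} and Corollary \ref{cor:cohomology}.

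\begin{theorem}\label{thm:main}
Let $\kappa$ and $a_1,\dots,a_r$ be generic (Definition \ref{def:generic}).
The series $I_\gamma(F)$ converge for small $p$ and continue analytically to
all non-resonant $p$. For such $p$:

(a) For every cycle $\gamma$, the function
$\Psi_\gamma=a_1^{\theta_1}\cdots a_r^{\theta_r}I_\gamma(\omega_V)$ solves
\eqref{eqn:qkz}, where the exponents are given by \eqref{eqn:theta}.

(b) Let $D=\dim V[\nu]$. For any cycles $\gamma_1,\dots,\gamma_D$ we have:
\begin{equation}\label{eqn:det}
\bigwedge_{j=1}^D I_{\gamma_j}(\omega_V)=
\prod_{\alpha>0}\prod_{k\geq1}
\left[\frac{(q^{(\alpha,\nu+k\alpha)}p^\alpha;\kappa)_\infty}
{(q^{-(\alpha,\nu+k\alpha)}p^\alpha;\kappa)_\infty}\right]^{\dim V[\nu+k\alpha]}
\bigwedge_{j=1}^D I^0_{\gamma_j}(\omega_V)
\end{equation}
The cycles can be chosen so that the last factor is non-zero. Then
$\Psi_{\gamma_1},\dots,\Psi_{\gamma_D}$ form a fundamental solution.

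(c) The map $\xi\mapsto\xi(\omega_V)$ is an isomorphism
$V[\nu]^*\xrightarrow{\sim}\CN_{\bn}/\CJ_{\bn}(p)$.
\end{theorem}

Jackson integral solutions go back to \cite{Ma,Re,Va} for $\mathfrak{sl}_2$
and to \cite{TV1} for $\mathfrak{gl}_n$. For $\mathfrak{sl}_2$, the models for
(b) and (c) are due to Tarasov--Varchenko \cite{TV2}. Aganagic--Okounkov
\cite{AO} obtained fundamental integral solutions from Nakajima quiver
varieties, which in finite type covers tensor products of fundamental modules
for simply laced $\fg$. The weight function was defined in all types by
Enriquez--Khoroshkin--Pakuliak \cite{EKP}, who deduced its rationality on
finite-dimensional modules from a conjecture. For its recent study in
classical types, see \cite{LPR}. We know of no earlier fundamental integral
solution, or determinant formula, for arbitrary simple modules in any type
beyond type $A$.

The key idea comes from Negu\c{t} \cite{N1}: a shuffle algebra factors into
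slope subalgebras, as one sees by removing the ``hinges'' of an element one at
a time. We run this argument in a bimodule, both at $0$ and at $\infty$. What
remains is a finite-dimensional window, spanned by the components of
$\omega_V$. Sliding the window past one slope subalgebra contributes one
rational factor to \eqref{eqn:det}.

Several other ingredients are borrowed. The bimodule, its twisted commutators,
its residue operators and a splitting by growth conditions were introduced by
Feigin--Jimbo--Miwa--Mukhin \cite{FJMM}, for Fock modules of quantum toroidal
$\mathfrak{gl}_1$ and $\kappa=1$. Residue descriptions of simple modules appear
in \cite{N2}. The deduction of \eqref{eqn:qkz} from the coproduct property of
$\omega_V$ follows \cite{Re,TV1}. Difference equations in $p$ built from
wall-crossing operators are studied in \cite{EV,OS,Z}.

Section \ref{sec:shuffle} reviews the shuffle algebra and the universal
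$R$-matrix. Section \ref{sec:slope} constructs the window, and Section
\ref{sec:integrals} proves Theorem \ref{thm:main}. Section \ref{sec:special}
derives a Selberg type evaluation in all types and lists some open problems. We
do not treat rational levels, where $\kappa$ is a rational power of $q$.

\section{The shuffle algebra of a quantum affine algebra}
\label{sec:shuffle}

\subsection{}
Let $d_{ij}=(\alpha_i,\alpha_j)$, where short roots have square length 2. We
identify $\BN^I$ with the positive cone of the root lattice, and write
$|\bk|=\sum_i k_i$. A function of \textbf{degree} $\bk$ is a rational function
of $k_i$ variables of each color $i$, symmetric in the variables of each color.
The color of a variable $z_b$ is denoted by $i_b$. For disjoint sets of
variables $A,B$ we put:
$$
\zeta_{ij}(x)=\frac{x-q^{-d_{ij}}}{x-1},\qquad
\zeta\Big(\frac{z_A}{z_B}\Big)=\prod_{b\in A,\,c\in B}
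\zeta_{i_bi_c}\Big(\frac{z_b}{z_c}\Big)
$$
We omit the colors when the variables determine them. Note that
$\zeta_{ij}(0)=q^{-d_{ij}}$ and $\zeta_{ij}(\infty)=1$. The \textbf{shuffle
product} is:
\begin{equation}\label{eqn:product}
F*G=\sum_{A\sqcup B}F(z_A)G(z_B)\,\zeta\Big(\frac{z_A}{z_B}\Big)
\end{equation}
where we sum over all splittings of the variables with the appropriate numbers
of each color. The shuffle algebra $\CS$ is generated by the monomials
$e_{i,d}=z^d$ in one variable of color $i$, for $d\in\BZ$. We write
$\CS_{\bk,d}$ for its part of degree $\bk$ and homogeneous degree $d$, and
$\CS_+$ for the sum of the parts with $\bk\neq0$.

Given a function $F$ and a non-empty set $A$ of its variables, replace $z_A$ by
$\xi z_A$. Let $\ord_AF$ be the order of vanishing at $\xi=0$, and $\deg_AF$
the order of the pole at $\xi=\infty$. These only depend on the vector $\bk$
which counts the colors in $A$, so we also write $\ord_{\bk}F$ and
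$\deg_{\bk}F$.

\subsection{}
Let $U$ be the quantum affine algebra with trivial central charge, in the
conventions of \cite{N2}, except that we multiply $f_{i,d}$ by
$q^{-d_{ii}/2}-q^{d_{ii}/2}$. It is generated by $e_{i,d}$, $f_{i,d}$ and the
commuting coefficients of series $\phi_i^\pm(y)\in U[[y^{\mp1}]]$. The
$e_{i,d}$ generate a copy of $\CS$ (\cite{NT}), and for $E\in\CS$ we have:
\begin{align}
&E\,\phi_i^\pm(y)=\phi_i^\pm(y)\,E\prod_b\frac{\zeta(z_b/y)}{\zeta(y/z_b)}
\label{eqn:rel 1}\\
&[e_{j,k},f_{i,d}]=\delta_{ij}\CT\,y^{k+d}\big(\phi_i^-(y)-\phi_i^+(y)\big)
\label{eqn:rel 2}
\end{align}
Here $y$ has color $i$ and $\CT$ is the constant term. The Hopf pairing between
the two halves of $U$ is given by:
\begin{equation}\label{eqn:pairing}
\langle E,f_{i_1,d_1}\cdots f_{i_n,d_n}\rangle=
\CT_{|z_1|\ll\dots\ll|z_n|}
\frac{z_1^{d_1}\cdots z_n^{d_n}E(z)}{\prod_{b<c}\zeta(z_b/z_c)}
\end{equation}
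Tensor products are taken with respect to the Drinfeld--Jimbo coproduct, given
on Chevalley generators by $\Delta(e)=e\otimes1+k\otimes e$ and
$\Delta(f)=f\otimes k^{-1}+1\otimes f$. Its universal $R$-matrix satisfies
$(1\otimes\Delta)\CR=\CR_{13}\CR_{12}$.

We will use the following known facts. Part (a) combines the PBW theorem of
\cite{Be} with the shuffle description of the Borel subalgebra in \cite{N2}.
Parts (b) and (c) are the factorization of \cite{KT,Da}, in the form given in
\cite[Sections 2--3]{EKP}.

\begin{theorem}\label{thm:known}
(a) The subalgebra
$\CS^{\geq0}=\{E\in\CS:\ord_{\bk}E\geq0\text{ for all }\bk\}$ is generated by
$\{e_{i,d}\}_{d\geq0}$, and:
\begin{equation}\label{eqn:pbw}
\sum_{\bk,d}\dim\CS^{\geq0}_{\bk,d}\,x^{\bk}t^d=
\prod_{\alpha>0}\prod_{d\geq0}\frac1{1-x^\alpha t^d}
\end{equation}

(b) The pairing \eqref{eqn:pairing} between $\CS^{\geq0}$ and the subalgebra
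generated by $\{f_{i,d}\}_{d\leq0}$ is perfect in each degree. Let $\{E_j\}$
and $\{F_j\}$ be dual homogeneous bases.

(c) We have $\CR=\big(\sum_jE_j\otimes F_j\big)\CK\CR^-$. Here $\CR^--1$ is a
sum of tensors whose second factors lie in $\CS_+$, while $\CK$ is built from
the $\phi^\pm_i$ and satisfies:
$$
\CK(E\otimes1)\CK^{-1}=E\otimes\prod_b\phi^-_{i_b}(z_b)\qquad(E\in\CS)
$$
\end{theorem}

\subsection{}
All modules are of type 1. A finite-dimensional simple module $V$ of highest
weight $\lambda$ has a highest vector $v$, which is killed by $\CS_+$ and
satisfies $\phi_i^\pm(y)v=\psi_i(y)v$. The $\psi_i$ are rational functions with:
$$
\psi_i(\infty)=q^{(\lambda,\alpha_i)}=\psi_i(0)^{-1}
$$
and $\psi=(\psi_i)_{i\in I}$ is called the $\ell$-weight of $v$. We write
$\psi(z_A)=\prod_{b\in A}\psi_{i_b}(z_b)$, and $F^\psi$ for the product of $F$
with $\psi$ of all its variables. Thus $(F*G)^\psi=F^\psi*G^\psi$.

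The module $V(a)$ is obtained by rescaling the action of elements of loop
degree $d$ by $a^d$, so its $\ell$-weight is $\psi(z/a)$. A tensor product of
highest vectors is again killed by $\CS_+$, and $\ell$-weights multiply
(\cite{CP}). For any such vector $v\in V$, the \textbf{weight function} of
\cite{EKP} is the series:
$$
\omega_V=\sum_jE_j\otimes F_jv
$$
Clearly $\omega_{V(a)}(z)=\omega_V(z/a)$, and any module map which respects
highest vectors respects weight functions.

\begin{proposition}[\cite{EKP}]\label{prop:coproduct}
If $V''$ has $\ell$-weight $\psi''$, which we expand at $0$, then:
\begin{equation}\label{eqn:coproduct}
\omega_{V'\otimes V''}=\omega_{V''}*(\omega_{V'})^{\psi''}
\end{equation}
\end{proposition}

\begin{proof}
By Theorem \ref{thm:known}(c) we have $\CR(1\otimes v)=\omega_VK_\psi$, where
$K_\psi$ is invertible and $K_\psi E=E^\psi K_\psi$. Applying
$(1\otimes\Delta)\CR=\CR_{13}\CR_{12}$ to $v'\otimes v''$ gives:
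$$
\omega_{V'\otimes V''}K_{\psi'\psi''}=\omega_{V''}K_{\psi''}\,\omega_{V'}K_{\psi'}
=\big(\omega_{V''}*(\omega_{V'})^{\psi''}\big)K_{\psi''}K_{\psi'}
$$
The $v'\otimes v''$ component says that $K_{\psi'\psi''}=K_{\psi''}K_{\psi'}$,
and we may cancel this factor.
\end{proof}

\section{Slope subalgebras and windows}
\label{sec:slope}

\subsection{}\label{sub:bimodule}
In this Section, $V$ is any finite-dimensional simple module, with highest
weight $\lambda$ and $\ell$-weight $\psi$. We fix $\nu=\lambda-\bn$, and only
consider degrees $\leq\bn$. Let:
$$
\CN=\text{span}\{E*(E')^\psi:E,E'\in\CS\}
$$
This space is stable under $F\mapsto E*F$ and $F\mapsto F*E^\psi$. For
$p\in\BC^I$, let $\CJ(p)\subset\CN$ be the span of the twisted commutators:
$$
[E,F]_p=E*F-\kappa^dp^{\bk}\,F*E^\psi\qquad
(E\in\CS_{\bk,d},\ \bk\neq0,\ F\in\CN)
$$
In particular, $\CJ(0)=\CS_+*\CN$. Explicitly, $\CN$ is spanned by the
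symmetrizations of:
\begin{equation}\label{eqn:span}
z_1^{d_1}\cdots z_l^{d_l}\prod_{b>j}\psi_{i_b}(z_b)
\prod_{b<c}\zeta\Big(\frac{z_b}{z_c}\Big)
\end{equation}
for all $0\leq j\leq l$ and all colors and exponents. So $\CN$ is stable under
multiplication by symmetric Laurent polynomials. Its elements only have poles,
of bounded order, at $z_b=z_c$ and at the poles of $\psi_{i_b}(z_b)$. We will
use two further observations.

(i) If $F\in\CN_{\bl}$ and we scale $\bk$ of its variables by $\xi$, then all
coefficients of the expansions at $\xi=0$ and $\xi=\infty$ lie in
$\CS_{\bk}\otimes\CN_{\bl-\bk}$. Indeed, in \eqref{eqn:span} the factors $\psi$
of the scaled variables, and the factors $\zeta$ which join scaled to unscaled
variables, expand into monomials.

(ii) Order the variables of $F\in\CN$ in any way, and expand $F$ in a region:
$$
|z_1|\ll\dots\ll|z_j|\ll1\ll|z_{j+1}|\ll\dots\ll|z_l|
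$$
If $A$ is an initial segment of $z_1,\dots,z_j$, then $\ord_AF$ is the least
degree in $z_A$ of a monomial in this expansion. The monomials of that degree
add up to the lowest coefficient in $\xi$. The same goes for $\deg_A$, greatest
degrees and final segments of $z_{j+1},\dots,z_l$. Indeed, these statements
hold for Laurent polynomials and for the inverses of the linear factors of the
denominator, and they pass to products.

\subsection{}
Choose $\bm\in\BR_{<0}^I$ with $\bm\cdot\bn>-1$, such that $1$ and the entries
of $\bm$ are linearly independent over $\BQ$. For $\mu\in\BR$, put:
$$
\ell_\mu(\bk)=\bm\cdot\bk+\mu|\bk|
$$
The \textbf{slope} of a pair $(\bk,d)$, with $0<\bk\leq\bn$ and $d\in\BZ$, is
the number $\mu$ such that $d=\ell_\mu(\bk)$. The slopes form a discrete subset
of $\BR\backslash\BZ$. Pairs with the same slope are proportional, and the
slope is positive if and only if $d\geq0$. Define:
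\begin{align*}
\CN^{\geq\mu}&=\{F\in\CN:\ord_{\bk}F\geq\ell_\mu(\bk)\text{ for all }\bk\neq0\}\\
\CN_{\leq\mu}&=\{F\in\CN:\deg_{\bk}F\leq\ell_\mu(\bk)\text{ for all }\bk\neq0\}
\end{align*}
and define $\CN^{>\mu}$, $\CN_{<\mu}$ by strict inequalities. The same notation
applies to $\CS$, which is the case $\psi=1$, and it agrees with that of
Theorem \ref{thm:known}(a). As $\zeta$ and $\psi$ are finite and non-zero at
$0$ and $\infty$, any of these conditions that holds for both $E$ and $F$ also
holds for $E*F$ and $F*E^\psi$.

\begin{definition}
The \textbf{slope subalgebras} and the \textbf{windows} are:
$$
\CB_\mu=\CS^{\geq\mu}\cap\CS_{\leq\mu},\qquad
\CW^\mu=\CN^{\geq\mu}\cap\CN_{<\mu}
$$
\end{definition}

Thus $\CW^0$ consists of those $F\in\CN$ with $\ord_{\bk}F\geq0$ and
$\deg_{\bk}F<0$ for all $\bk\neq0$. Let $\sigma$ denote multiplication by the
product of all the variables. It is an automorphism of the algebra $\CS$, it
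preserves $\CN$ and $\CJ(0)$, and it takes $\CB_\mu$ to $\CB_{\mu+1}$ and
$\CW^\mu$ to $\CW^{\mu+1}$.

\begin{proposition}\label{prop:factor}
For any $\mu$, the shuffle product gives isomorphisms:
\begin{equation}\label{eqn:factor}
\CB_\mu\otimes\CN^{>\mu}\xrightarrow{\sim}\CN^{\geq\mu},\qquad
\CB_\mu\otimes\CN_{<\mu}\xrightarrow{\sim}\CN_{\leq\mu}
\end{equation}
The first remains an isomorphism if we intersect $\CN^{>\mu}$ and
$\CN^{\geq\mu}$ with $\CN_{\leq\mu}$. The second remains an isomorphism if we
intersect $\CN_{<\mu}$ and $\CN_{\leq\mu}$ with $\CN^{\geq\mu'}$, for any
$\mu'\leq\mu$.
\end{proposition}

\begin{proof}
We adapt the argument of \cite{N1}. For $F\in\CN^{\geq\mu}$, scale $\bk\neq0$
of its variables by $\xi$, and let $\lead_{\bk}F$ be the coefficient of
$\xi^{\ell_\mu(\bk)}$ at $\xi=0$. Call $\bk$ a \textbf{hinge} of $F$ if this
coefficient is non-zero. So $F\in\CN^{>\mu}$ if and only if $F$ has no hinges.

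Let $E\in\CB_\mu$ have degree $\bk\neq0$, and let $G\in\CN^{>\mu}$ have degree
$\bl$. A summand of $E*G$ or $G*E^\psi$ can only contribute to a hinge if none
of the variables of $G$ is scaled. So all the hinges of these two products are
$\leq\bk$, and:
\begin{equation}\label{eqn:lead}
\lead_{\bk}(E*G)=q^{-(\bk,\bl)}E\otimes G,\qquad
\lead_{\bk}(G*E^\psi)=q^{-(\bk,\lambda)}E\otimes G
\end{equation}
Given a relation $\sum E_j*G_j=0$, apply $\lead_{\bk}$ for the largest degrees
$\bk$ of the $E_j$, and continue downward. This shows that the first map in
\eqref{eqn:factor} is injective.

\begin{claim}\label{claim:hinge}
If $\bk$ is a hinge of $F$ with $|\bk|$ maximal, then
$\lead_{\bk}F\in\CB_\mu\otimes\CN^{>\mu}$. Moreover, its second tensor factors
satisfy any upper bound on the $\deg_B$ that $F$ satisfies.
\end{claim}

By the Claim and \eqref{eqn:lead}, we may subtract from $F$ an element of the
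image so as to remove the hinge $\bk$, while only creating smaller hinges.
After finitely many steps no hinges remain, which proves surjectivity. If
$F\in\CN_{\leq\mu}$, the last sentence of the Claim keeps the whole procedure
inside $\CN_{\leq\mu}$.

For the second map, interchange $0$ with $\infty$ and $\ord$ with $\deg$, and
reverse all inequalities. Formula \eqref{eqn:lead} is then replaced, for
$G\in\CN_{<\mu}$, by:
\begin{equation}\label{eqn:lead infty}
\lead^\infty_{\bk}(E*G)=E\otimes G,\qquad
\lead^\infty_{\bk}(G*E^\psi)=q^{(\bk,\lambda-\bl)}E\otimes G
\end{equation}
The procedure preserves $\CN^{\geq\mu'}$ because
$\CB_\mu\subset\CS^{\geq\mu'}$.

\begin{proof}[Proof of Claim \ref{claim:hinge}]
Let $A$ be the set of scaled variables and $L=\lead_{\bk}F$. By observation
(i), $L\in\CS\otimes\CN$. We now apply observation (ii) three times.

If $B\subset A$, choose a region in which $B$ and $A$ are initial segments. It
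shows that $\ord_BL\geq\ord_BF\geq\ell_\mu(B)$. Since $L$ is homogeneous of
degree $\ell_\mu(A)$ in $z_A$, the same inequality for $A\backslash B$ gives
$\deg_BL\leq\ell_\mu(B)$. So the first tensor factors lie in $\CB_\mu$.

If $B\neq\emptyset$ is disjoint from $A$, make $A$ and $A\sqcup B$ initial
segments. By the maximality of $|\bk|$ we get
$\ord_BL\geq\ord_{A\sqcup B}F-\ell_\mu(A)>\ell_\mu(B)$. Finally, making $A$
initial and $B$ final gives $\deg_BL\leq\deg_BF$.
\end{proof}
\end{proof}

\subsection{}
Call $\mu$ a \textbf{wall} if it is the slope of a pair $(\alpha,d)$, where
$\alpha\leq\bn$ is a positive root. This pair is then unique. The dimensions in
the next statement are also found in \cite{N3}.

\begin{proposition}\label{prop:wall}
If $\mu$ is not a wall, then $\CB_\mu=\BC$. If $\mu$ is the wall of
$(\alpha,d)$, then $\CB_\mu=\BC[X]$ for some $X\in\CS_{\alpha,d}$. In the
latter case, let $u=\kappa^dp^\alpha$, let $k\geq1$, and let
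$G\in\CN_{\bn-k\alpha}$. Then:
\begin{equation}\label{eqn:triangular}
[X,X^{k-1}*G]_p=\big(1-uq^{\mp(\alpha,\nu+k\alpha)}\big)X^k*G-uX^{k-1}*G'
\end{equation}
where $G'=G*X^\psi-q^{\mp(\alpha,\nu+k\alpha)}X*G$. With the upper sign,
$G\in\CN^{>\mu}$ implies $G'\in\CN^{>\mu}$. With the lower sign,
$G\in\CN_{<\mu}$ implies $G'\in\CN_{<\mu}$.
\end{proposition}

\begin{proof}
Iterating the first isomorphism \eqref{eqn:factor} for $\psi=1$ gives
$\CS^{\geq0}\cong\bigotimes_{\mu>0}\CB_\mu$. The Hilbert series of $\CB_\mu$
only involves monomials of slope $\mu$. Take logarithms in \eqref{eqn:pbw} and
collect the terms of slope $\mu>0$. We find that this series is
$(1-x^\alpha t^d)^{-1}$ at a wall, and is 1 otherwise. The automorphism
$\sigma$ extends this to all $\mu$.

Let $X$ span the part of $\CB_\mu$ of degree $\alpha$. Roots are primitive
lattice vectors, so any hinge is a multiple of $\alpha$. Therefore:
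$$
\lead_\alpha(X^k)=\big(1+q^{-(\alpha,\alpha)}+\dots+q^{-(k-1)(\alpha,\alpha)}\big)
X\otimes X^{k-1}
$$
By induction $X^k\neq0$, hence $\CB_\mu=\BC[X]$. Formula
\eqref{eqn:triangular} is a rearrangement of the definitions. The only possible
hinge of $G'$ is $\alpha$, and it is removed by \eqref{eqn:lead} or
\eqref{eqn:lead infty}, since $\lambda-(\bn-k\alpha)=\nu+k\alpha$.
\end{proof}

\begin{corollary}\label{cor:reduce}
If $p\in\BC^I$ satisfies \eqref{eqn:nonres}, for example if $p=0$, then:
$$
\CN_{\bn}=\CW^0_{\bn}+\CJ_{\bn}(p)
$$
More precisely, any $F\in\CN_{\bn}$ is a finite linear combination of elements
of $\CW^0_{\bn}$ and twisted commutators, whose coefficients are rational
functions of $p$ that are regular wherever \eqref{eqn:nonres} holds.
\end{corollary}

\begin{proof}
We have $F\in\CN^{\geq\mu}$ for $\mu\ll0$. At a wall, Proposition
\ref{prop:factor} writes $F=\sum_kX^k*G_k$ with $G_k\in\CN^{>\mu}$. By
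\eqref{eqn:triangular} and descending induction on $k$, we may move $F$ into
$\CN^{>\mu}$ by subtracting twisted commutators. In doing so, we only divide by
factors $1-uq^{-(\alpha,\nu+k\alpha)}$. Away from the walls we have
$\CN^{\geq\mu}=\CN^{>\mu}$. After finitely many walls, $F$ lies in
$\CN^{\geq0}$.

Now $F\in\CN^{\geq0}\cap\CN_{\leq\mu}$ for $\mu\gg0$. We lower $\mu$ to $0$ in
the same way, using the lower sign in \eqref{eqn:triangular}. This does not
leave $\CN^{\geq0}$, by the last sentence of Proposition \ref{prop:factor} and
because $X\in\CS^{\geq0}$ for positive walls.
\end{proof}

\subsection{}
It remains to identify the window with $V^*$. For $F\in\CN$, single out a
variable $y$ of color $i$, and put:
$$
\partial_{i,d}F=(\CT_{y=0}-\CT_{y=\infty})\,
\frac{y^dF(y,z)}{\prod_b\zeta(y/z_b)}
$$
This lies in $\CN$ by observation (i), and we set it to $0$ if $F$ has no
variable of color $i$. Let $v^*\in V^*$ be the covector dual to the highest
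vector $v$.

\begin{lemma}\label{lem:rho}
There is a surjection $\rho:\CN\to V^*$ which kills $\CJ(0)$, sends $E^\psi$ to
$v^*E$, and satisfies the following for $F\in\CN_{\bn}$ and $n=|\bn|$:
\begin{align}
\rho(F)(f_{i_1,d_1}\cdots f_{i_n,d_n}v)
&=\partial_{i_n,d_n}\cdots\partial_{i_1,d_1}F\label{eqn:rho}\\
&=(-1)^n\sum_x\Res_{z_1=x_1}\cdots\Res_{z_n=x_n}
\frac{z_1^{d_1}\cdots z_n^{d_n}F(z)}{\prod_{b<c}\zeta(z_b/z_c)}
\prod_b\frac{dz_b}{z_b}\label{eqn:rho res}
\end{align}
The sum is finite, and each $x_b$ is a pole of some $\psi_i$ times a power of
$q$.
\end{lemma}

\begin{proof}
Consider $\partial_{i,d}(e_{j,k}*F)$. The summand of \eqref{eqn:product} in
which $y$ is the variable of $e_{j,k}$ contributes the Laurent polynomial
$y^{k+d}F$, whose two constant terms cancel. By observation (i), the other
summands contribute an element of $\CS_+*\CN$. So $\partial_{i,d}$ preserves
$\CJ(0)$. Separating the summands in the same way gives:
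$$
\partial_{i,d}(F*e_{j,k}^\psi)=(\partial_{i,d}F)*e_{j,k}^\psi+
\delta_{ij}F\cdot(\CT_{y=0}-\CT_{y=\infty})\,
y^{k+d}\psi_i(y)\prod_b\frac{\zeta(z_b/y)}{\zeta(y/z_b)}
$$
By \eqref{eqn:rel 1} and \eqref{eqn:rel 2}, this is the rule for moving
$f_{i,d}$ to the left in $v^*Ee_{j,k}f_{i,d}$. By induction on the degree,
$\partial_{i,d}(E^\psi)=(E')^\psi$ for some $E'\in\CS$ with
$v^*Ef_{i,d}=v^*E'$.

Any $F\in\CN$ is congruent to some $E^\psi$ modulo $\CJ(0)$, and we have shown
that $v^*E$ satisfies \eqref{eqn:rho}. The $f_{i,d}$ generate $V$ from $v$, so
$\rho(F)=v^*E$ is well-defined. It is surjective because $V$ is simple.

The right-hand side of \eqref{eqn:rho} is an integral in which $z_b$ runs over
the boundary of an annulus $r_b<|z_b|<1/r_b$, with $r_1\ll\dots\ll r_n\ll1$.
Evaluating it by residues, first in $z_n$ and last in $z_1$, gives
\eqref{eqn:rho res}.
\end{proof}

\begin{proposition}\label{prop:window}
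The map $\rho$ restricts to an isomorphism $\CW^0_{\bn}\cong V[\nu]^*$, and its
kernel is $\CJ(0)$. The inverse is $\xi\mapsto\xi(\omega_V)$. In particular,
each weight component of $\omega_V$ is the expansion at $0$ of a rational
function.
\end{proposition}

\begin{proof}
Let $w\in\CW^0_{\bn}$, and let $\widehat w$ be its expansion at $0$ into
homogeneous components. These lie in $\CS^{\geq0}$ by observations (i) and
(ii). Take $d_1,\dots,d_n\leq0$ in \eqref{eqn:rho}. We obtain a signed sum of
constant terms, indexed by the set $A$ of variables which are expanded at
$\infty$. If $A\neq\emptyset$, then all the monomials which occur have negative
degree in $z_A$, because $\deg_Aw<0$. So only $A=\emptyset$ contributes, and
this term is the pairing \eqref{eqn:pairing} with $\widehat w$. By Theorem
\ref{thm:known}(b):
$$
\rho(w)(\omega_V)=\sum_jE_j\,\rho(w)(F_jv)=\sum_jE_j\langle\widehat w,F_j\rangle
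=\widehat w
$$
Thus $\rho$ is injective on $\CW^0_{\bn}$. All the assertions now follow from
Lemma \ref{lem:rho} and the $p=0$ case of Corollary \ref{cor:reduce}.
\end{proof}

\section{Hypergeometric integrals and wall-crossing}
\label{sec:integrals}

\subsection{}
Let $\psi^{(s)}$ be the $\ell$-weight of $V_s$. Let $\Lambda\subset\BC^*$ be
the subgroup generated by $q$ and by the zeroes and poles of all the
$\psi^{(s)}_i$.

\begin{definition}\label{def:generic}
We call $\kappa$ and $a=(a_1,\dots,a_r)$ \textbf{generic} if
$\kappa^j\notin\Lambda$ for all $j\neq0$, and
$a_s/a_t\notin\kappa^{\BZ}\Lambda$ for all $s\neq t$.
\end{definition}

We assume this from now on. Then the tensor product of any of the $V_s(a_s)$,
in any order, is simple (\cite{Ch}). So Section \ref{sec:slope} applies to $V$,
with $\psi_i(z)=\prod_s\psi_i^{(s)}(z/a_s)$. The operator $R_{st}(a_s/a_t)$
fixes the highest vector, and its composition with the flip is the isomorphism
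$V_s(a_s)\otimes V_t(a_t)\cong V_t(a_t)\otimes V_s(a_s)$.

\subsection{}
Let $n=|\bn|$. A \textbf{cycle} $\gamma$ consists of the following, for each
$1\leq b\leq n$: a color $i_b$, an index $1\leq s_b\leq r$, an element
$y_b\in\Lambda$ and an integer $j_b$. We require that
$\sum_b\alpha_{i_b}=\bn$. Write $d_{bc}=d_{i_bi_c}$, and define:
$$
x_b=a_{s_b}y_b,\qquad g(z)=\prod_b\Big(\frac{z_b}{x_b}\Big)^{j_b},\qquad
\pi_b=p_{i_b}\,q^{(\lambda,\alpha_{i_b})+\sum_{c<b}d_{bc}-\sum_{c>b}d_{bc}}
$$
The \textbf{phase function} is:
\begin{equation}\label{eqn:phase}
\Phi(z)=\prod_b\prod_{j\geq1}\frac{\psi_{i_b}(\kappa^{-j}z_b)}{\psi_{i_b}(\infty)}
\cdot\prod_{b<c}\Big(1-\frac{z_c}{z_b}\Big)
\frac{(\kappa q^{d_{bc}}z_c/z_b;\kappa)_\infty}
{(q^{-d_{bc}}z_c/z_b;\kappa)_\infty}
\end{equation}
For a rational function $H(z_1,\dots,z_n)$, we define:
\begin{equation}\label{eqn:integral}
I_\gamma(H)=\sum_{\bh\in\BZ^n}\pi_1^{h_1}\cdots\pi_n^{h_n}
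\Res_{z_1=x_1}\cdots\Res_{z_n=x_n}
g(z)\,(\Phi H)(\kappa^{h_1}z_1,\dots,\kappa^{h_n}z_n)\prod_b\frac{dz_b}{z_b}
\end{equation}
Call $H$ \textbf{tame} if its poles in $(\BC^*)^n$ lie on the divisors
$z_b=z_c$ and $z_b\in a_s\Lambda$. All elements of $\CN_{\bn}$ are tame.

The singularities of all the summands of \eqref{eqn:integral}, for tame $H$,
belong to one locally finite family of divisors. Those which pass through $x$
have the form $z_b=x_b$ or $z_b/x_b=z_c/x_c$. So every iterated residue is an
integral over the same torus:
$$
T=\{|z_b/x_b-1|=\varepsilon_b\},\qquad 1\gg\varepsilon_1\gg\dots\gg\varepsilon_n
$$

\begin{lemma}\label{lem:shift}
Let $H$ be tame. Then only $\bh\in\BN^n$ contribute to \eqref{eqn:integral}, so
$I_\gamma(H)$ is a power series in $p$. For any splitting $A\sqcup B$ of the
variables, we have:
\begin{equation}\label{eqn:shift}
I_\gamma(H)=\prod_{b\in A}p_{i_b}\cdot
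I_\gamma\left(\psi(z_A)\frac{\zeta(z_B/z_A)}{\zeta(\kappa z_A/z_B)}
H(\kappa z_A,z_B)\right)
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $b$ is the largest index with $h_b<0$. The poles of $\Phi H$ that
involve $z_b$, and no earlier variable, are of two kinds:
$z_b\in\kappa^ja_s\Lambda$, or $z_b\in\kappa^jq^{\BZ}z_c$ with $c>b$. In both
cases $j\geq0$. By genericity, such a pole passes through
$(\kappa^{h_1}x_1,\dots,\kappa^{h_n}x_n)$ only if $h_b=j$, respectively
$h_b=h_c+j$, and both are impossible. The poles that involve an earlier
variable $z_c$ lie outside the circle of $z_b$, as
$\varepsilon_c\gg\varepsilon_b$. So the integral over $z_b$ vanishes.

Let $\eta(y)$ be the factor of \eqref{eqn:phase} indexed by $b<c$, as a
function of $y=z_c/z_b$. Then
$\eta(\kappa y)/\eta(y)=q^{-d_{bc}}\zeta(1/y)/\zeta(\kappa y)$, and therefore:
\begin{equation}\label{eqn:cocycle}
\prod_{b\in A}\pi_b\cdot\frac{\Phi(\kappa z_A,z_B)}{\Phi(z)}=
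\prod_{b\in A}p_{i_b}\cdot\psi(z_A)\frac{\zeta(z_B/z_A)}{\zeta(\kappa z_A/z_B)}
\end{equation}
So the two sides of \eqref{eqn:shift} agree term by term, after adding 1 to
$h_b$ for $b\in A$.
\end{proof}

Apply \eqref{eqn:shift} to each summand of $E*F$, where $A$ is the set of
variables of $E$. This gives the first of the following identities, and the
second is clear from \eqref{eqn:integral}:
\begin{equation}\label{eqn:two}
I_\gamma([E,F]_p)=0,\qquad I_\gamma(\sigma F)(p)=I_{\sigma\gamma}(F)(\kappa p)
\end{equation}
Here $\sigma\gamma$ is obtained by multiplying $g$ by $z_1\cdots z_n$, so it is
a scalar multiple of a cycle. We extend $I_\gamma$ linearly to linear
combinations of cycles.

\begin{proposition}\label{prop:converge}
For $F\in\CN_{\bn}$, the series $I_\gamma(F)$ converges for small $p$. It
continues to a meromorphic function on $\BC^I$, which is holomorphic wherever
\eqref{eqn:nonres} holds. For small $p$, the function $I_\gamma(\omega_V)$ is
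holomorphic in $a$ near any generic point.
\end{proposition}

\begin{proof}
The functions $\zeta^{\pm1}$ and $\psi$ are finite at $0$ and $\infty$. So the
ratios \eqref{eqn:cocycle} are bounded on the union of all translates of $T$ by
powers of $\kappa$. Hence $\Phi F$ is bounded by $C^{1+|\bh|}$ on the $\bh$-th
translate, for some constant $C$. This gives convergence on a polydisc which
does not depend on $g$. The same torus and the same bound work for all nearby
$a$, and $\omega_V$ is holomorphic in $a$ by \eqref{eqn:coproduct}.

Fix the colors and the point $x$. As $\CW^0_{\bn}$ is finite-dimensional, one
polydisc serves for all $g$ and all $w\in\CW^0_{\bn}$. By \eqref{eqn:two}, we
have $I_\gamma(w)(p)=I_{\sigma\gamma}(\sigma^{-1}w)(\kappa p)$. Corollary
\ref{cor:reduce} reduces $\sigma^{-1}w$ to the window with rational
coefficients. This enlarges the polydisc by the factor $|\kappa|^{-1}$, and we
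may repeat. The new poles violate \eqref{eqn:nonres}, a condition which is
invariant under $p\mapsto\kappa p$. The case of any $F$ follows from Corollary
\ref{cor:reduce}.
\end{proof}

\subsection{}
Choose complex numbers $\theta_1,\dots,\theta_r$ such that:
\begin{equation}\label{eqn:theta}
\kappa^{\theta_s}=q^{-(\lambda_s,\bn)}\prod_{b\,:\,s_b=s}\pi_b
\end{equation}

\begin{proposition}\label{prop:qkz}
The function $\Psi_\gamma=a_1^{\theta_1}\cdots a_r^{\theta_r}I_\gamma(\omega_V)$
satisfies \eqref{eqn:qkz}.
\end{proposition}

\begin{proof}
The definition makes sense for any order of the tensor factors, and $I_\gamma$
does not depend on this order. Module maps respect weight functions, so moving
the factor $s$ to the right of an adjacent factor $t$ multiplies $\Psi_\gamma$
by $R_{st}(a_s/a_t)$. Let $V'$ be the tensor product of all the factors other
than $V_s$, and let $\psi'$ be its $\ell$-weight. Then \eqref{eqn:qkz} is
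equivalent to:
\begin{equation}\label{eqn:cyclic}
\Psi_\gamma\text{ for }V'\otimes V_s(\kappa a_s)\quad=\quad
P_s\cdot\big(\Psi_\gamma\text{ for }V_s(a_s)\otimes V'\big)
\end{equation}
By Proposition \ref{prop:converge}, it is enough to compare the series in $p$.
Let $\chi(z)=\psi^{(s)}(z/\kappa a_s)$, and use a hat for the objects in which
$a_s$ is replaced by $\kappa a_s$. By \eqref{eqn:coproduct}, the weight
function on the left of \eqref{eqn:cyclic} is a sum of the tame terms:
$$
\omega_{V_s}\Big(\frac{z_A}{\kappa a_s}\Big)\,\omega_{V'}(z_B)\,\chi(z_B)\,
\zeta\Big(\frac{z_A}{z_B}\Big)
$$
We apply \eqref{eqn:shift} to each of them, with $\widehat\psi=\chi\psi'$. The
result is:
$$
P_s\,\chi(z_A)\chi(z_B)\cdot\omega_{V'}(z_B)\,
\omega_{V_s}\Big(\frac{z_A}{a_s}\Big)\,\psi'(z_A)\,\zeta\Big(\frac{z_B}{z_A}\Big)
$$
By \eqref{eqn:coproduct} again, these add up to
$P_s\,(\omega_{V_s(a_s)\otimes V'})^\chi$. Now \eqref{eqn:phase} gives
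$\widehat\Phi^{\chi}=q^{(\lambda_s,\bn)}\Phi$. Moreover, $\widehat x$ is
obtained from $x$ by multiplying the coordinates with $s_b=s$ by $\kappa$, and
this change divides \eqref{eqn:integral} by $\prod_{s_b=s}\pi_b$. Altogether:
$$
\widehat I_\gamma(\omega_{V'\otimes V_s(\kappa a_s)})=
\kappa^{-\theta_s}P_s\,I_\gamma(\omega_{V_s(a_s)\otimes V'})
$$
which is \eqref{eqn:cyclic}.
\end{proof}

\begin{proposition}\label{prop:span}
The functionals $I^0_\gamma$ span the dual of
$\CN_{\bn}/\CJ_{\bn}(0)\cong V[\nu]^*$. Hence the vectors
$I^0_\gamma(\omega_V)$ span $V[\nu]$.
\end{proposition}

\begin{proof}
These functionals kill $\CJ(0)$ by \eqref{eqn:two}. By Lemma \ref{lem:shift},
$I_\gamma^0$ is the $\bh=0$ term of \eqref{eqn:integral}. By genericity,
$\Phi\prod_{b<c}\zeta(z_b/z_c)$ is holomorphic and non-zero at $x$. A residue
only involves a finite jet of $g$, of an order which is uniform on $\CN_{\bn}$,
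and the monomials $g$ span all jets. So every summand of \eqref{eqn:rho res} is
a linear combination of the $I^0_\gamma$. Their common kernel therefore lies in
$\ker\rho$, and we conclude by Proposition \ref{prop:window}.
\end{proof}

\subsection{}
We now turn to the determinant. Call $a$ \textbf{very generic} if it is generic
and no $\kappa^j$ with $j\neq0$ lies in the group $\Gamma$ generated by
$\Lambda,a_1,\dots,a_r$. Such points are dense, as they form the complement of
countably many hypersurfaces.

\begin{lemma}\label{lem:rigid}
Let $a$ be very generic, and let $\gamma$ be a linear combination of cycles. If
$I_\gamma^0$ vanishes on $\CN_{\bn}$, then so does $I_\gamma$.
\end{lemma}

\begin{proof}
Let $I^{\be}_\gamma\in\CN_{\bn}^*$ be the coefficient of $p^{\be}$. By
\eqref{eqn:two}, we have
$I^{\be}_\gamma\circ\sigma=\kappa^{|\be|}I^{\be}_{\sigma\gamma}$. For a single
cycle, the relevant residues vanish if we multiply $g$ by a large power of
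$z_1\cdots z_n-x_1\cdots x_n$. So $I^{\be}_\gamma$ is always a sum of
generalized eigenvectors of $\sigma$, with eigenvalues in
$\kappa^{|\be|}\Gamma$. In particular, Proposition \ref{prop:span} shows that
the eigenvalues of $\sigma$ on $(\CN_{\bn}/\CJ_{\bn}(0))^*$ lie in $\Gamma$.

Suppose that $\be\neq0$ and that all the lower coefficients of $I_\gamma$
vanish. Then $I^{\be}_\gamma$ kills $\CJ(0)$, by the first identity in
\eqref{eqn:two}. Since $\Gamma$ and $\kappa^{|\be|}\Gamma$ are disjoint, we get
$I^{\be}_\gamma=0$. The Lemma follows by induction.
\end{proof}

\begin{proposition}\label{prop:det}
Formula \eqref{eqn:det} holds.
\end{proposition}

\begin{proof}
Each coefficient of the two series in $p$ is holomorphic near any generic $a$.
So we may assume that $a$ is very generic. By Lemma \ref{lem:rigid}, we may
also assume that $I^0_{\gamma_1},\dots,I^0_{\gamma_D}$ are linearly
independent, since otherwise both sides vanish.

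Let $\mu>0$ be the wall of $(\alpha,d)$, with $X$ and $u$ as in Proposition
\ref{prop:wall}. The windows just after and just before $\mu$ are:
$$
\CW^+=\CN^{>\mu}\cap\CN_{\leq\mu},\qquad\CW^-=\CN^{\geq\mu}\cap\CN_{<\mu}
$$
Both lie in $\overline\CW=\CN^{\geq\mu}\cap\CN_{\leq\mu}$, and Proposition
\ref{prop:factor} gives:
\begin{equation}\label{eqn:closed}
\overline\CW=\bigoplus_{k\geq0}X^k*\CW^+=\bigoplus_{k\geq0}X^k*\CW^-
\end{equation}
So $\CW^+$ and $\CW^-$ are complements to the same subspace
$X*\overline\CW\subset\ker\rho$. The window does not change between walls. By
Proposition \ref{prop:window} and induction on the number of walls, $\rho$ maps
every $\CW^\mu$ with $\mu\geq0$ isomorphically onto $V^*$, in all degrees
$\leq\bn$.

Fix a basis of $V[\nu]^*$, lift it to a basis $w_1^\mu,\dots,w_D^\mu$ of each
$\CW^\mu_{\bn}$, and put:
$$
\Delta_\mu(p)=\det\big(I_{\gamma_j}(w^\mu_{j'})\big)_{1\leq j,j'\leq D}
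$$
By Proposition \ref{prop:window}, the left-hand side of \eqref{eqn:det} is
$\Delta_0(p)$ times the dual volume element.

\begin{claim}\label{claim:cross}
If $\Delta_+$ and $\Delta_-$ correspond to $\CW^+$ and $\CW^-$, then:
$$
\Delta_-=\Delta_+\prod_{k\geq1}
\left[\frac{1-uq^{(\alpha,\nu+k\alpha)}}{1-uq^{-(\alpha,\nu+k\alpha)}}
\right]^{\dim V[\nu+k\alpha]}
$$
\end{claim}

Let us first deduce the Proposition. The elements $\sigma w_j^0$ form a basis
of $\CW^1_{\bn}$. Let $\delta\neq0$ be the determinant of $\sigma$ on
$\CN_{\bn}/\CJ_{\bn}(0)$. By Lemma \ref{lem:rigid}, the
$I_{\sigma\gamma_j}$ are linear combinations of the $I_{\gamma_j}$, with a
constant matrix of determinant $\delta$. So \eqref{eqn:two} gives:
$$
\delta\,\Delta_1(p)=\det\big(I_{\gamma_j}(\sigma w^0_{j'})(p)\big)=
\det\big(I_{\sigma\gamma_j}(w^0_{j'})(\kappa p)\big)=\delta\,\Delta_0(\kappa p)
$$The walls between 0 and 1 are those of the pairs $(\alpha,d)$ with
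$\alpha\leq\bn$ and $0\leq d<|\alpha|$. By Claim \ref{claim:cross}, we obtain:
$$
\Delta_0(p)=\Delta_0(\kappa p)\prod_{\alpha>0}\prod_{d=0}^{|\alpha|-1}\prod_{k\geq1}
\left[\frac{1-\kappa^dp^\alpha q^{(\alpha,\nu+k\alpha)}}
{1-\kappa^dp^\alpha q^{-(\alpha,\nu+k\alpha)}}\right]^{\dim V[\nu+k\alpha]}
$$
where roots $\alpha\not\leq\bn$ have exponent zero. The product in
\eqref{eqn:det} satisfies the same equation. A power series solution is
determined by its constant term, so \eqref{eqn:det} follows.

\begin{proof}[Proof of Claim \ref{claim:cross}]
Consider the following maps, which depend on $p$ through $u$:
$$
M^\pm(u):\CW^\pm_{\bn}\oplus\overline\CW_{\bn-\alpha}\longrightarrow
\overline\CW_{\bn},\qquad(w,F)\mapsto w+[X,F]_p
$$
By \eqref{eqn:closed}, $M^\pm(0)$ is an isomorphism. If $G\in\CW^\pm$, then the
element $G'$ of \eqref{eqn:triangular} also lies in $\CW^\pm$, where we use the
upper sign for $\CW^+$ and the lower sign for $\CW^-$. So $M^\pm(u)$ is
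triangular with respect to \eqref{eqn:closed}, and:
$$
\frac{\det M^\pm(u)}{\det M^\pm(0)}=
\prod_{k\geq1}\big(1-uq^{\mp(\alpha,\nu+k\alpha)}\big)^{\dim V[\nu+k\alpha]}
$$
The composition $M^-(u)^{-1}M^+(u)$ is the identity on
$\overline\CW_{\bn-\alpha}$. Its other diagonal block is a map
$Y(u):\CW^+_{\bn}\to\CW^-_{\bn}$ such that $w-Y(u)w$ is a twisted commutator.
By \eqref{eqn:two}, we get $\Delta_+=\Delta_-\det Y(u)$ in the chosen bases.
These bases are matched by $Y(0)$, because $\rho$ kills $\CJ(0)$. Hence
$\det Y(u)$ is the displayed product for the upper sign, divided by the one for
the lower sign.
\end{proof}
\end{proof}

\begin{corollary}\label{cor:cohomology}
For non-resonant $p$, the vectors $I_\gamma(\omega_V)$ span $V[\nu]$, and:
$$
\CN_{\bn}=\CW^0_{\bn}\oplus\CJ_{\bn}(p)
$$
\end{corollary}

\begin{proof}
The product in \eqref{eqn:det} is finite and non-zero by \eqref{eqn:nonres}, so
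the first statement follows from Proposition \ref{prop:span}. By Proposition
\ref{prop:window}, it says that the $I_\gamma$ separate the elements of
$\CW^0_{\bn}$. They kill $\CJ(p)$, so the sum in Corollary \ref{cor:reduce} is
direct.
\end{proof}

Together with Proposition \ref{prop:window}, this gives part (c) of Theorem
\ref{thm:main} and completes its proof.

\section{Connections to special functions}
\label{sec:special}

\subsection{}
When $V[\nu]$ is one-dimensional, \eqref{eqn:det} evaluates a single multiple
series. The answer is particularly simple for extremal weights.

\begin{corollary}\label{cor:selberg}
If $\nu$ lies in the Weyl group orbit of $\lambda$, then for any cycle:
\begin{equation}\label{eqn:selberg}
I_\gamma(\omega_V)=I_\gamma^0(\omega_V)\prod_{\alpha>0,\ (\alpha,\nu)<0}
\frac{(q^{-(\alpha,\nu)}p^\alpha;\kappa)_\infty}
{(q^{(\alpha,\nu)}p^\alpha;\kappa)_\infty}
\end{equation}
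\end{corollary}

\begin{proof}
Let $m=-2(\alpha,\nu)/(\alpha,\alpha)$. No weight of $V$ is longer than $\nu$,
so only $1\leq k\leq m$ contribute to \eqref{eqn:det}. The reflection in
$\alpha$ exchanges $\nu+k\alpha$ with $\nu+(m-k)\alpha$, so the factors with
$0<k<m$ cancel. For $k=m$ the multiplicity is 1, and
$(\alpha,\nu+m\alpha)=-(\alpha,\nu)$.
\end{proof}

\begin{example}
Let $\fg=\mathfrak{sl}_2$, $\psi(z)=(qz-q^{-1})/(z-1)$ and $n=1$. The window is
spanned by $1/(z-1)$, and $\pi_1=pq$. Taking $x_1=1$ and $g=1$, formula
\eqref{eqn:selberg} becomes the $q$-binomial theorem:
$$
\sum_{h\geq0}\Big(\frac pq\Big)^h\prod_{j=1}^h\frac{1-q^2\kappa^{j-1}}{1-\kappa^j}
=\frac{(qp;\kappa)_\infty}{(q^{-1}p;\kappa)_\infty}
$$
\end{example}

\subsection{}
Products of the shape \eqref{eqn:selberg} were found in type $A$ by
Dinkins--Smirnov \cite{DS}, as vertex functions of zero-dimensional quiver
varieties. One may view \eqref{eqn:selberg} as a difference analogue, in all
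types, of the Selberg integrals predicted by Mukhin--Varchenko \cite{MV}. We
make no claim about that conjecture itself.

Proposition \ref{prop:factor} and Lemma \ref{lem:shift} do not use the fact
that $\fg$ is of finite type, whereas Proposition \ref{prop:wall} does.

\begin{problem}
Extend \eqref{eqn:det} to Kac--Moody algebras, and compare the resulting
version of \eqref{eqn:selberg} with the $(q,t)$-hook formula of Okada
\cite{Ok}.
\end{problem}

\begin{problem}
Describe the solutions of \eqref{eqn:qkz} that are given by hypergeometric
integrals when $\kappa$ is a rational power of $q$.
\end{problem}

\end{document}
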